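\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\ep}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{cor}{Corollary}[theorem]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\title[Sobolev regularity of branched quasiregular maps]{Sharp Sobolev regularity of branched quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $n\ge3$, how smooth a quasiregular map with nonempty branch set can be. For $n-2\le p\le\infty$, the class $W^{s,p}_{\loc}$ contains such a map if and only if $s<\frac n{n-2}$. In particular, the theorem of Martio, Rickman and V\"ais\"al\"a on the local injectivity of $C^{n/(n-2)}$ quasiregular maps is sharp in all dimensions, which was previously known for $n=3,4$. The examples come from quasiconformal maps of $\R^n$ that snowflake a $k$-plane with any exponent in the optimal range $\frac kn<\alpha\le1$. We construct these by alternating accordion folds with Nash-Kuiper corrugations. We also prove that branching is impossible when the dilatation tensor belongs to $W^{1,4}_{\loc}$, whatever the dimension, and that for $n=3,4$ the sharp condition is $W^{1,2}_{\loc}$.
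\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a domain and $K\ge1$. A continuous map $f\in W^{1,n}_{\loc}(\Omega,\R^n)$ is \emph{$K$-quasiregular} if $|Df|^n\le KJ_f$ almost everywhere. All quasiregular maps in this article are nonconstant. Such a map solves the Beltrami system
\begin{equation}\label{eq:belt}\tag{B}
Df^{\,t}\,Df=J_f^{2/n}\,G_f ,
\end{equation}
where the \emph{dilatation tensor} $G_f$ is a bounded field of positive symmetric matrices of determinant one. The \emph{branch set} $B_f$ is the closed set of points at which $f$ is not a local homeomorphism.

In the plane, the Sobolev theory of \eqref{eq:belt} is well developed. Clop, Faraco, Mateu, Orobitg and Zhong \cite{CFMOZ} showed that solutions gain a derivative over a Sobolev dilatation. Di Plinio, Green and Wick \cite{DGW} made this quantitative by treating quasiconformal Jacobians as Muckenhoupt weights. Branching is harmless in that theory, because by Sto\"ilow factorization it is carried by a holomorphic map.

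For $n\ge3$, branching is an obstruction to regularity. The basic example is the winding map
\begin{equation}\label{eq:wind}
w_d(t,re^{i\theta})=(t,re^{id\theta}),\qquad t\in\R^{n-2},\quad d=2,3,\dots,
\end{equation}
which is Lipschitz but not $C^1$. Two questions therefore come before any higher dimensional regularity theory.
\begin{enumerate}
\item How much regularity of $f$ is compatible with branching?
\item How much regularity of $G_f$ is compatible with branching?
\end{enumerate}

\subsection{Sobolev regularity of branched maps}
It follows from work of Martio, Rickman and V\"ais\"al\"a \cite{MRV} and Sard's theorem that quasiregular maps of class $C^{n/(n-2)}$ do not branch; see \cite[p.~12]{Rickman} and \cite{BH}. In his 1978 ICM address, V\"ais\"al\"a \cite{VaisalaICM} asked whether $C^1$ is already enough. Bonk and Heinonen \cite{BH} showed that it is not, by constructing branched maps of class $C^{3-\ep}$ in $\R^3$. Kaufman, Tyson and Wu \cite{KTW} then reached $C^{2-\ep}$ in $\R^4$. For $n\ge5$ they obtained $C^{1+\ep(n)}$ for some $\ep(n)>0$, leaving open whether $\frac n{n-2}$ is the true threshold.

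Our main result settles this problem and extends the threshold to the Sobolev scale. For noninteger $s$, $W^{s,p}$ denotes the Sobolev-Slobodeckij space, and $W^{s,\infty}=C^s$ is the H\"older space.

\begin{theorem}\label{thm:main}
Let $n\ge3$.
\begin{itemize}
\item[i.] For every $s<\frac n{n-2}$ and every integer $d\ge2$, there is a quasiregular map $f:\R^n\to\R^n$ of degree $d$ and class $C^s_{\loc}$ whose branch set is homeomorphic to $\R^{n-2}$. The map $f$ is $C^\infty$ outside $B_f$.
\item[ii.] If $s\ge\frac n{n-2}$ and $n-2\le p\le\infty$, then every quasiregular map in $W^{s,p}_{\loc}(\Omega,\R^n)$ is a local homeomorphism.
\end{itemize}
\end{theorem}

Thus, for $p\ge n-2$, the class $W^{s,p}_{\loc}$ contains a branched quasiregular map exactly when $s<\frac n{n-2}$. The restriction on $p$ in part ii is necessary, since $w_d\in W^{s,p}_{\loc}$ whenever $s<1+\frac2p$. In other words, neither index of the scale invariant space $W^{\frac n{n-2},n-2}$ can be lowered.

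Heinonen \cite[\S7]{Heinonen} isolated two obstacles to part i in high dimensions. One needs a quasiconformal map that expands a plane of codimension two at nearly the largest possible rate, and that map has to be smooth off the plane. The next theorem removes both obstacles, in every codimension. We write $\R^k$ for $\R^k\times\{0\}\subset\R^n$.

\begin{theorem}\label{thm:snow}
Let $1\le k<n$ and $\frac kn<\alpha\le1$, and set $\varrho(x)=\dist(x,\R^k)$. There is a quasiconformal homeomorphism $g$ of $\R^n$, smooth outside $\R^k$, such that
\begin{align}
|Dg(x)v|&\sim\varrho(x)^{\alpha-1}|v|, && x\notin\R^k,\ v\in\R^n,\label{eq:g1}\\
|D^mg(x)|&\lesssim_m\varrho(x)^{\alpha-m}, && x\notin\R^k,\ m\ge1,\label{eq:g2}\\
|g(x)-g(x')|&\sim|x-x'|^\alpha, && x\in\R^k,\ x'\in\R^n.\label{eq:g3}
\end{align}
The implicit constants depend only on $n$ and $\alpha$, and on $m$ where indicated.
\end{theorem}

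As a consequence, we obtain the optimal target dimension in Assouad's embedding theorem for Euclidean spaces. We also find that every $\mathrm A_1$ power of the distance to a subspace is comparable to a quasiconformal Jacobian.

\begin{cor}\label{cor:snow}
For $1\le k<n$ and $0<\alpha\le1$, the following are equivalent.
\begin{itemize}
\item[a.] $\alpha>\frac kn$.
\item[b.] The metric space $(\R^k,|x-x'|^\alpha)$ has a bilipschitz embedding into $\R^n$.
\item[c.] $\varrho^{\,n(\alpha-1)}$ is comparable to the Jacobian of a quasiconformal map of $\R^n$.
\end{itemize}
\end{cor}

For $k=1$, the embeddings in b are due to Assouad \cite{Assouad}, and products of his curves cover the case $n\ge k(\lfloor1/\alpha\rfloor+1)$. David and Toro \cite{DT} constructed quasiconformal snowflakings of hyperplanes for $\alpha$ sufficiently close to $1$. Their maps are the source of the exponent $1+\ep(n)$ in \cite{KTW}.

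The difficulty in Theorem \ref{thm:snow} is that a nearly space-filling snowflake must be bent through large angles at infinitely many scales, so that distortion tends to accumulate. We give the tasks of filling space and of removing distortion to two separate operations. The first is an accordion fold, of the kind used to embed one rectangle in another; see e.g.\ \cite{Guth}. It stretches $\R^k$ by an arbitrarily large factor, wastes only a bounded factor of volume, and has distortion independent of the stretch. The second uses the corrugations of Nash \cite{Nash} and Kuiper \cite{Kuiper} to bring the distortion near $\R^k$ back to an absolute constant. It is very wasteful, but its cost is also independent of the stretch, and so becomes negligible. Ideas of Nash have been applied to a different snowflake embedding problem by Tao \cite{Tao}.

\subsection{Beltrami systems with Sobolev dilatation}
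We turn to the second question. Martio, Ryazanov and Vuorinen \cite{MRyV} proved that $B_f$ is empty when $n\ge3$ and $G_f$ has vanishing mean oscillation. This covers $G_f\in W^{1,p}_{\loc}$ for $p\ge n$, the counterpart of the critical and supercritical ranges of \cite{DGW}. In fact, a subcritical exponent that does not grow with the dimension is enough.

\begin{theorem}\label{thm:dil}
Let $n\ge3$ and let $f:\Omega\to\R^n$ be quasiregular. Each of the following conditions implies that $f$ is a local homeomorphism.
\begin{itemize}
\item[i.] $G_f\in W^{1,2}_{\loc}(\Omega)$ and $n\le4$.
\item[ii.] $G_f\in W^{1,2}_{\loc}(\Omega)$ and every point has fewer than $120$ preimages.
\item[iii.] $G_f\in W^{1,4}_{\loc}(\Omega)$.
\end{itemize}
\end{theorem}

The exponent in i and ii is sharp, since $G_{w_2}\in W^{1,p}_{\loc}$ for all $p<2$. The closest earlier result at this exponent is the theorem of Heinonen and Kilpel\"ainen \cite{HK} that $W^{2,2}_{\loc}$ maps of bounded length distortion do not branch. There $|Df|$ is assumed to be bounded above and below.

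Theorem \ref{thm:dil} rests on a lower bound for the size of the branch set. The classical estimate $\HH^{n-2}(f(B_f))>0$ of \cite{MRV} concerns the image, whereas a hypothesis on $G_f$ gives information in the domain. Below, $i(x,f)$ is the local index.

\begin{theorem}\label{thm:size}
Let $n\ge3$ and let $f:\Omega\to\R^n$ be continuous, discrete, open and sense-preserving, with $B_f\ne\emptyset$. If $n\le4$, or if $i(x,f)<120$ for some $x\in B_f$, then $\HH^{n-2}(B_f)>0$. If $n\ge5$, then in any case $\HH^{n-4}(B_f)>0$.
\end{theorem}

The case $n=3$ is due to Martio and Rickman \cite{MR}. Our proof studies the local monodromy group, as Aaltonen and Pankka \cite{AP} do for the topological dimension of $B_f$. Both $n-4$ and $120$ are optimal in Theorem \ref{thm:size}, by the example of Church and Timourian \cite{CT}. Namely, if $\Gamma$ is the binary icosahedral group, then $(\R^4/\Gamma)\times\R^{n-4}$ is homeomorphic to $\R^n$ for $n\geq5$. The quotient map has degree $120$ and branches along an $(n-4)$-plane.

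Two matters are not settled here. We do not prove that the exponent $4$ in Theorem \ref{thm:dil} is optimal for $n\ge5$, and we do not determine the critical smoothness in Theorem \ref{thm:main} for $p<n-2$.

\subsection*{Structure of the article}
Section \ref{s:prelim} collects the preliminaries and two lemmas on branch points. Section \ref{s:snow} contains the proofs of Theorem \ref{thm:snow} and Corollary \ref{cor:snow}. Theorem \ref{thm:main} is proved in Section \ref{s:main}, and Theorems \ref{thm:dil} and \ref{thm:size} in Section \ref{s:dil}. The proof of the corrugation step, Lemma \ref{lem:reset}, is deferred to Section \ref{s:reset}.

\section{Blow-ups at branch points}\label{s:prelim}

Throughout this section $n\ge3$ and $f:\Omega\to\R^n$ is quasiregular. We use the following facts. The first three are in the monograph \cite{Rickman}, and the last is from \cite[\S2]{GMRV}.
\begin{itemize}
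\item[(Q1)] $f$ is discrete, open and sense-preserving, $J_f>0$ almost everywhere, and $|B_f|=0$.
\item[(Q2)] If $B_f\ne\emptyset$, then $\HH^{n-2}(f(B_f))>0$.
\item[(Q3)] If $f$ is $C^\infty$, then $B_f=\emptyset$.
\item[(Q4)] Let $x\in\Omega$ and $r_j\to0$. After passing to a subsequence, there are $c_j>0$ such that the maps $f_j(z)=c_j(f(x+r_jz)-f(x))$ converge locally uniformly to a nonconstant quasiregular map $h:\R^n\to\R^n$.
\end{itemize}
We call $h$ a \emph{blow-up} of $f$ at $x$. If $h$ is injective near $0$, then the stability of the degree gives $i(0,f_j)=1$ for large $j$, so that $x\notin B_f$. Hence
\begin{equation}\label{eq:blow}
x\in B_f\ \Longrightarrow\ 0\in B_h\quad\text{for every blow-up $h$ of $f$ at $x$.}
\end{equation}

For a ball $B$, let $E(f,B)$ be the infimum of $|B|^{-1}\int_B|f-P|$ over all polynomial maps $P$ of degree at most two.

\begin{lemma}\label{lem:poly}
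If $x\in B_f$, there is a constant $C_x$ such that, for all small $r>0$,
\[
\diam f(B(x,r))\le C_x\,E(f,B(x,r)).
\]
\end{lemma}

\begin{proof}
Otherwise the ratio of $E(f,B(x,r))$ to $\diam f(B(x,r))$ tends to zero along a sequence $r_j\to0$. The maps $f_j$ of (Q4) are uniformly bounded on $B(0,1)$, so $E(f_j,B(0,1))\to0$. The blow-up is therefore a polynomial on $B(0,1)$. This contradicts (Q3) and \eqref{eq:blow}.
\end{proof}

The next lemma is a pointwise form of the criterion in \cite{MRyV}.

\begin{lemma}\label{lem:dil}
Suppose that $G_f\in W^{1,p}_{\loc}(\Omega)$ for some $1\le p<n$. Then $\HH^{n-p}(B_f)=0$.
\end{lemma}

\begin{proof}
By \cite[\S2.4.3]{EG}, we have $r^{p-n}\int_{B(x,r)}|DG_f|^p\to0$ as $r\to0$ for $\HH^{n-p}$-almost every $x$. Fix such an $x$ and take $f_j\to h$ as in (Q4). By the Poincar\'e inequality, a subsequence of $G_{f_j}$ converges almost everywhere in $B=B(0,1)$ to a constant positive matrix $A$ of determinant one.

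The functions $|Df_j|^n$ are equi-integrable on $B$, by the Caccioppoli inequality and Gehring's higher integrability theorem. Lower semicontinuity, \eqref{eq:belt} and the weak continuity of the Jacobian then give
\[
\int_B\big(\tr (Dh\,A^{-1}Dh^t)\big)^{\frac n2}
\le\liminf_{j\to\infty}\int_B\big(\tr (Df_j\,G_{f_j}^{-1}Df_j^t)\big)^{\frac n2}
=n^{\frac n2}\int_BJ_h .
\]
By the equality case of the inequality of arithmetic and geometric means, $Dh\,A^{-1/2}$ is conformal almost everywhere in $B$. The Liouville theorem of Gehring and Reshetnyak \cite[Ch.~5]{IM} shows that $h$ is injective on $B$. Thus $x\notin B_f$ by \eqref{eq:blow}.
\end{proof}

\section{Proof of Theorem \ref{thm:snow} and Corollary \ref{cor:snow}}\label{s:snow}

Fix $1\le k<n$. Write $x=(t,y)\in\R^k\times\R^{n-k}$ and
\[
V_r=\R^k\times[-r,r]^{n-k}.
\]
A \emph{perturbation} is a $C^\infty$ diffeomorphism $\Phi$ of $\R^n$, equal to the identity outside $V_1$, such that $\Phi-\id$ and $\Phi^{-1}-\id$ are bounded together with each of their derivatives. A family of perturbations is \emph{bounded} if each of these bounds is uniform over the family.

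Perturbations preserve $V_1$ and form a group. If $\Phi$ is a perturbation, then so is $\Lambda\Phi\Lambda^{-1}$ for every diagonal linear map $\Lambda$ with entries in $(0,1]$.

\subsection{The two operations}
The first operation stretches each of the $k$ tangential directions by $j^{n-k}$, while leaving room $j^{-k}/2$ in each of the $n-k$ normal directions. By a volume count, this is optimal up to a constant.

\begin{lemma}\label{lem:fold}
There is $L=L(n)\ge1$ with the following property. For each integer $j\ge20$, with $\delta=j^{-k}/2$, there is a perturbation $\Phi$ such that $F(t,y)=\Phi(j^{k-n}t,y)$ satisfies
\[
|DF|\le L,\qquad|(DF)^{-1}|\le L,\qquad|D^2F|\le L/\delta\qquad\text{on }V_\delta .
\]
\end{lemma}

\begin{proof}
We begin in the plane. Join the segments $\{4m\}\times[-\frac j2,\frac j2]$, $m\in\Z$, alternately at the top and at the bottom, by congruent copies of one fixed smooth U-turn. Take the U-turn close to a semicircle of radius $2$, with curvature at most $\frac23$. This gives a smooth meander whose normal neighborhood of radius $1$ is embedded and lies in $\{|y|<j-1\}$.

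Parametrize the meander at constant speed by $\gamma$, in such a way that $\gamma(t+8j)=\gamma(t)+(8,0)$. One period has length $2j+O(1)$, so the speed is comparable to $1$. With $\nu$ the left unit normal, the embedding
\[
a(t,y)=\gamma(t)+y\nu(t),\qquad|y|\le1,
\]
has $Da$, $(Da)^{-1}$ and $D^2a$ bounded independently of $j$.

The map $(t,y)\mapsto a(jt,y)$ descends to an orientation-preserving embedding of $(\R/8\Z)\times[-1,1]$ into the cylinder $(\R/8\Z)\times(-j,j)$, homotopic to the inclusion. Such an embedding of an annulus is isotopic to the inclusion. Extend the isotopy to a compactly supported isotopy of the cylinder, and lift it. After translating $\gamma$ by a period if necessary, we obtain periodic diffeomorphisms $\phi_\sigma$ of $\R^2$, $0\le\sigma\le1$, supported in $\{|y|<j\}$, with
\[
\phi_0=\id,\qquad\phi_1(t/j,y)=a(t,y)\quad\text{for }|y|\le1 .
\]

For $1\le i\le k+1$ put $b_i=j^{1-i}/2$, so that $b_1=\frac12$ and $b_{k+1}=\delta$. For $i\le k$ let $\phi^i_\sigma(z)=b_{i+1}\phi_\sigma(z/b_{i+1})$, which is supported in $\{|y|<b_i\}$. The map $(t,y)\mapsto\phi_1^i(t/j,y)$ sends the strip $\{|y|\le b_{i+1}\}$ into $\{|y|<b_i\}$. On that strip, its derivative and the inverse of its derivative are bounded by an absolute constant $C$, and its second derivative is bounded by $C/b_{i+1}\le C/\delta$.

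Now return to $\R^n$. For $1\le i\le k$ and $1\le l\le n-k$, let $A_{i,l}$ replace the pair $(t_i,y_l)$ by $\phi^i_\sigma(t_i/j,y_l)$ and leave the other coordinates unchanged. Here $\sigma\in[0,1]$ is a smooth function of the remaining $y$-coordinates. It equals $1$ when they all lie in $[-\frac23,\frac23]$, and $0$ when one of them lies outside $[-1,1]$. If $n-k=1$, take $\sigma=1$. Set
\[
F_l=A_{1,l}\circ A_{2,l}\circ\dots\circ A_{k,l},\qquad F=F_1\circ\dots\circ F_{n-k}.
\]
Each $A_{i,l}$ is the linear map dividing $t_i$ by $j$, followed by a perturbation. Moving all the linear maps to the right shows that $F(t,y)=\Phi(j^{k-n}t,y)$ for a perturbation $\Phi$.

Finally, follow a point of $V_\delta$ through the composition. The coordinate $y_l$ is changed only by $F_l$, and no $y$-coordinate ever leaves $[-\frac12,\frac12]$. Hence each $A_{i,l}$ is evaluated where $\sigma=1$ and $|y_l|\le b_{i+1}$. There are $k(n-k)$ factors, so the chain rule gives the stated bounds.
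\end{proof}

The second operation removes distortion near $\R^k$. It is proved in Section \ref{s:reset}.

\begin{lemma}\label{lem:reset}
For each $M\ge1$ there are constants $R,M'\ge1$ and $0<\ep_0<1$, and a bounded family $\mathcal X$ of perturbations, all depending only on $M$ and $n$, with the following property. Let $\psi$ be a $C^\infty$ diffeomorphism of $\R^n$ such that
\begin{equation}\label{eq:class}
|D\psi|\le M,\qquad|(D\psi)^{-1}|\le M,\qquad|D^2\psi|\le M\qquad\text{on }V_1 .
\end{equation}
Then there is $\chi\in\mathcal X$ such that, on $V_{\ep_0}$ and for all $v\in\R^n$,
\begin{equation}\label{eq:reset}
\tfrac12R|v|\le|D(\psi\circ\chi)v|\le2R|v|,\qquad|D^2(\psi\circ\chi)|\le M' .
\end{equation}
\end{lemma}

\subsection{Proof of Theorem \ref{thm:snow}}
For $\alpha=1$ take the identity. Assume from now on that $\frac kn<\alpha<1$.

\subsubsection{Choice of parameters}
Take $L$ from Lemma \ref{lem:fold}, and apply Lemma \ref{lem:reset} with $M=3L$. Let $C_0\ge1$ be an upper bound for $L|D\chi|$ over $\chi\in\mathcal X$. All of these constants depend only on $n$. For an integer $j\ge20$, put
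\[
\delta=\tfrac12j^{-k},\qquad
\ep=2R^{-\frac1{1-\alpha}}\,j^{\frac{k-n\alpha}{1-\alpha}},\qquad
\lambda=\ep\delta j^{k-n},\qquad
\mu=R\ep\delta .
\]
Since $(\ep\delta)^{1-\alpha}=R^{-1}j^{(k-n)\alpha}$, we have
\begin{equation}\label{eq:mu}
\mu=\lambda^\alpha .
\end{equation}
The hypothesis $\alpha>\frac kn$ says exactly that $\ep\to0$ as $j\to\infty$. Fix $j$ so large that
\begin{equation}\label{eq:small}
\ep\le\ep_0,\qquad\ep M'L\le1,\qquad C_0^2\ep\le\tfrac12 .
\end{equation}

Let $\Phi$ and $F$ be given by Lemma \ref{lem:fold} for this $j$, and set $\Phi_\ep(x)=\ep\Phi(x/\ep)$. As $j^{n-k}\lambda=\ep\delta<1$, there is a perturbation $\Theta$ with $\Theta(t,y)=(t,j^{n-k}y)$ on $V_\lambda$. Then
\begin{equation}\label{eq:model}
\Phi_\ep(\Theta(\lambda x))=\ep F(\delta x)\in V_\ep,\qquad x\in V_1 .
\end{equation}

\subsubsection{The iteration}
We construct diffeomorphisms $\psi_i$ of $\R^n$ satisfying \eqref{eq:class}, starting from $\psi_0=\id$. Given $\psi_i$, take $\chi_i\in\mathcal X$ from Lemma \ref{lem:reset} and define
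\[
\Psi_i=\chi_i\circ\Phi_\ep\circ\Theta,\qquad\psi_{i+1}(x)=\mu^{-1}\psi_i(\Psi_i(\lambda x)).
\]
The $\Psi_i$ form a bounded family of perturbations. By \eqref{eq:model},
\[
\psi_{i+1}(x)=(R\ep\delta)^{-1}(\psi_i\circ\chi_i)(\ep F(\delta x)),\qquad x\in V_1 .
\]
Thus $D\psi_{i+1}=R^{-1}D(\psi_i\circ\chi_i)\,DF$ on $V_1$. By \eqref{eq:reset}, this matrix and its inverse have norm at most $2L$. Moreover, by \eqref{eq:small},
\[
|D^2\psi_{i+1}|\le\frac{\ep\delta}R\,M'L^2+\frac\delta R\cdot2R\cdot\frac L\delta\le3L\qquad\text{on }V_1.
\]
So $\psi_{i+1}$ again satisfies \eqref{eq:class} with $M=3L$, and the induction continues.

The higher derivatives also remain bounded:
\begin{equation}\label{eq:higher}
\sup_i\|D^m\psi_i\|_{L^\infty(V_1)}<\infty,\qquad m\ge1 .
\end{equation}
To see this, note that $x\mapsto\Psi_i(\lambda x)$ maps $V_1$ into itself. On $V_1$ its first derivative is at most $C_0\ep\delta$, and its derivatives of each order are bounded uniformly in $i$. For $m\ge2$ we have $\mu^{-1}(C_0\ep\delta)^m\le(C_0^2\ep\delta)^{m-1}\le\frac12$. If \eqref{eq:higher} holds for all orders below $m$, the chain rule therefore gives
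\[
\|D^m\psi_{i+1}\|_{L^\infty(V_1)}\le\tfrac12\|D^m\psi_i\|_{L^\infty(V_1)}+C_m
\]
with $C_m$ independent of $i$. This proves \eqref{eq:higher} by induction on $m$.

\subsubsection{The limit map}
Put $g_i(x)=\mu^i\psi_i(\lambda^{-i}x)$ and $T_i(x)=\lambda^i\Psi_i(\lambda^{-i}x)$, so that
\[
g_0=\id,\qquad g_{i+1}=g_i\circ T_i .
\]
The map $T_i$ is the identity outside $V_{\lambda^i}$ and moves points by at most $C\lambda^i$. The map $g_i$ is $M(\mu/\lambda)^i$-Lipschitz on the convex set $V_{\lambda^i}$. Hence $|g_{i+1}-g_i|\lesssim\mu^i$. By \eqref{eq:mu} we have $\mu<1$, so $g_i$ converges uniformly to a continuous map $g_\infty$ at bounded distance from the identity.

For $i'>i$, the map $g_i^{-1}\circ g_{i'}=T_i\circ\dots\circ T_{i'-1}$ moves points by at most $C'\lambda^i$. The same is then true of $g_i^{-1}\circ g_\infty$. Consequently, $g_\infty(x)=g_\infty(x')$ implies $|x-x'|\le2C'\lambda^i$ for every $i$. So $g_\infty$ is injective and proper, and is therefore a homeomorphism of $\R^n$.

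Outside $V_1$ we have $g_\infty=\id$. Near a point $x\in V_{\lambda^i}\setminus V_{\lambda^{i+1}}$ we have
\[
g_\infty(x)=\mu^i\psi_i(\Psi_i(\lambda^{-i}x)),\qquad\varrho(x)\sim\lambda^i .
\]
By \eqref{eq:class}, \eqref{eq:mu} and \eqref{eq:higher}, $g_\infty$ satisfies \eqref{eq:g1} and \eqref{eq:g2} on $V_1\setminus\R^k$. In particular it has bounded distortion outside $\R^k$. Closed sets of $\sigma$-finite $\HH^{n-1}$ measure are removable for quasiconformal homeomorphisms \cite[Theorem 35.1]{VaisalaLN}, so $g_\infty$ is quasiconformal.

To obtain the estimates at all scales, consider $r^{-\alpha}(g_\infty(rx)-g_\infty(0))$ as $r\to0$. These maps are uniformly quasiconformal, and satisfy \eqref{eq:g1} and \eqref{eq:g2} on $V_{1/r}\setminus\R^k$ with fixed constants. Integrating \eqref{eq:g1} shows that they are uniformly $\alpha$-H\"older on compact sets. A subsequence converges locally uniformly, and smoothly outside $\R^k$. The limit $g$ satisfies \eqref{eq:g1} and \eqref{eq:g2}. It is thus nonconstant, and hence a quasiconformal homeomorphism of $\R^n$.

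It remains to check \eqref{eq:g3}. Let $x\in\R^k$ and $r=|x-x'|>0$, and choose $z$ with $|z-x|=\varrho(z)=r$. Quasiconformal maps of $\R^n$ are quasisymmetric, so by \eqref{eq:g1},
\[
|g(x)-g(x')|\sim|g(x)-g(z)|\sim|g(B(z,r/2))|^{1/n}\sim r^\alpha .
\]
This completes the proof of Theorem \ref{thm:snow}. \qed

\subsection{Proof of Corollary \ref{cor:snow}}
Theorem \ref{thm:snow} shows that a implies b and c. The converse implications are standard. If c holds, then $\varrho^{\,n(\alpha-1)}$ is locally integrable, which means $n\alpha>k$.

Suppose that $e$ is an embedding as in b. Its image has positive $\HH^{k/\alpha}$ measure, so $\alpha\ge\frac kn$. If $\alpha=\frac kn$, the image has a Lebesgue density point $e(x_0)$. As $r\to0$, a subsequence of $r^{-\alpha}(e(x_0+rx)-e(x_0))$ converges locally uniformly to an embedding of $\R^k$ with the same bounds. Its image is closed and dense in $\R^n$. Then $\R^k$ and $\R^n$ are homeomorphic, a contradiction. \qed

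\section{Proof of Theorem \ref{thm:main}}\label{s:main}

\subsection{Smooth maps with branching}
After increasing $s$, we may assume that $1<s<\frac n{n-2}$ and that $s$ is not an integer. Let $g$ be given by Theorem \ref{thm:snow} with $k=n-2$ and $\alpha=1/s$, and set
\[
f=w_d\circ g^{-1}.
\]
This map is quasiregular of degree $d$. Its branch set is $B_f=g(\R^{n-2})$, and it is smooth elsewhere.

Write $\Delta(z)=\dist(z,B_f)$. By \eqref{eq:g3}, $\Delta(g(x))\sim\varrho(x)^\alpha$. Differentiating the inverse function and using \eqref{eq:g1} and \eqref{eq:g2}, we obtain $|D^mg^{-1}|\lesssim_m\Delta^{s-m}$ outside $B_f$. By homogeneity, $|D^mw_d|\lesssim_{m,d}\varrho^{1-m}$. Since $\varrho\circ g^{-1}\sim\Delta^s$, the chain rule yields
\begin{equation}\label{eq:fder}
|D^mf(z)|\lesssim_{m,d}\Delta(z)^{s-m},\qquad z\notin B_f,\quad m\ge1 .
\end{equation}
The map $w_d$ fixes $\R^{n-2}$ and preserves distances to each of its points. So \eqref{eq:g3} also gives
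\begin{equation}\label{eq:fval}
|f(z)-f(z_0)|\sim|z-z_0|^s,\qquad z_0\in B_f,\quad z\in\R^n .
\end{equation}

Let $m=\lfloor s\rfloor$. By \eqref{eq:fval} and \eqref{eq:fder}, the derivatives of $f$ of orders $1,\dots,m$ exist and vanish on $B_f$, and are continuous on $\R^n$. We claim that
\[
|D^mf(z)-D^mf(z')|\lesssim|z-z'|^{s-m},\qquad z,z'\in\R^n .
\]
If $|z-z'|<\Delta(z)/2$, integrate the bound \eqref{eq:fder} for $D^{m+1}f$ along the segment from $z$ to $z'$. Otherwise $\Delta(z)$ and $\Delta(z')$ are at most $3|z-z'|$, and \eqref{eq:fder} bounds the two terms separately. This proves part i.

\subsection{Absence of branching at the critical index}
By the inclusions between Sobolev spaces with the same $p$, we may assume $s=\frac n{n-2}$. Put $q=n-2$, so that $sq=n$ and $p\ge q$. Let $[f]_U$ denote the top order seminorm of $f$ in $W^{s,p}(U)$. Since $s\le3$, the Poincar\'e inequality gives
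\begin{equation}\label{eq:poinc}
E(f,B(x,r))\lesssim r^{s-\frac np}[f]_{B(x,r)} .
\end{equation}

Fix a compact set $S\subset B_f$ and let $N_r$ be its open $r$-neighborhood. By (Q1), $|N_r|\to0$ as $r\to0$. By Lemma \ref{lem:poly}, $S$ is the union over large integers $j$ of the sets
\[
S_j=\big\{x\in S:\ \diam f(B(x,r))\le j\,E(f,B(x,r))\text{ for all }r<1/j\big\}.
\]
For small $r$, let $B_i$ be the balls of radius $r$ centered at a maximal $r$-separated subset of $S_j$. They cover $S_j$, lie in $N_r$, and have bounded overlap. By \eqref{eq:poinc} and H\"older's inequality,
\[
\sum_i\big(\diam f(B_i)\big)^q
\lesssim j^q\sum_i r^{n(1-\frac qp)}[f]_{B_i}^q
\lesssim j^q\,|N_r|^{1-\frac qp}\,[f]_{N_r}^q .
\]
The right-hand side tends to zero with $r$. For $p>q$ this is due to the power of $|N_r|$. For $p=q$ it follows from the absolute continuity of the integral defining $[f]_{N_r}$.

Hence $\HH^{n-2}(f(S_j))=0$ for all $j$, and so $\HH^{n-2}(f(B_f))=0$. By (Q2), $B_f$ is empty. This proves part ii. \qed

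\section{Proof of Theorems \ref{thm:dil} and \ref{thm:size}}\label{s:dil}

We need three classical results on finite groups and their actions. Here $\ell$ denotes a prime and $\Z_\ell=\Z/\ell\Z$.
\begin{itemize}
\item[(T1)] (Smith, see \cite[Ch.~V]{Borel}.) If $\Z_\ell$ acts continuously on an $n$-manifold, each component of the fixed set is a $\Z_\ell$-cohomology manifold. Its codimension is even when $\ell$ is odd. In particular the fixed set is locally connected, and its zero-dimensional components are isolated points.
\item[(T2)] (Borel \cite[Ch.~XIII]{Borel}.) Let $A=\Z_\ell\times\Z_\ell$ act on an $n$-manifold and fix a point $x$. For a subgroup $H$, let $n(H)$ be the $\Z_\ell$-cohomological dimension at $x$ of the fixed set of $H$. Then $n-n(A)=\sum_H(n(H)-n(A))$, summed over the subgroups of index $\ell$.
\item[(T3)] (Swan \cite{Swan}.) If a finite group $\Gamma$ has generalized quaternion Sylow $2$-subgroups, then its $2$-primary cohomology has period $4$. In particular, $H_3(\Gamma;\Z)\ne0$.
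\end{itemize}

We also use two properties of a relatively closed subset $S$ of an open ball $D\subset\R^n$. First, if $\HH^{n-m-1}(S)=0$, then $D\setminus S$ is $m$-connected, because almost every small translate of a Lipschitz image of an $(m+1)$-ball misses $S$. In this case the topological dimension of $S$ is at most $n-m-2$, by Szpilrajn's theorem. Second, Alexander duality gives
\begin{equation}\label{eq:alex}
H_i(D\setminus S;\Z)\cong\check H_c^{\,n-i-1}(S;\Z)=0,\qquad1\le i\le n-2-\dim S .
\end{equation}

\begin{lemma}\label{lem:action}
Let $f$ be as in Theorem \ref{thm:size} and suppose that $\HH^{n-2}(B_f)=0$. Let $x_0$ minimize $i(\cdot,f)$ on $B_f$. Then $x_0$ has a connected open neighborhood $U$, with $f(U)$ a ball, on which a group $\Gamma$ of order $i(x_0,f)\geq2$ acts. Writing $S=B_f\cap U$, the following hold.
\begin{itemize}
\item[i.] $f$ maps $S$ homeomorphically onto a relatively closed subset of $f(U)$, and $f:U\setminus S\to f(U)\setminus f(S)$ is a normal covering with deck group $\Gamma$.
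\item[ii.] The fixed set of every nontrivial element of $\Gamma$ is $S$.
\item[iii.] $\Gamma$ is perfect and has no subgroup of the form $\Z_\ell\times\Z_\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U_r$ be the component of $f^{-1}(B(f(x_0),r))$ containing $x_0$. We recall the properties of these normal neighborhoods from \cite[Ch.~I.4]{Rickman}. For a small $r_0$ and all $r\le r_0$, the map $f:U_r\to B(f(x_0),r)$ is proper and onto, and the local indices in each of its fibers add up to $i(x_0,f)$. Moreover, $U_r=U_{r_0}\cap f^{-1}(B(f(x_0),r))$, and $U_r$ shrinks to $x_0$ as $r\to0$.

By minimality, a branch point in $U_r$ is the only point of its fiber. Hence $f$ is a proper injection on $B_f\cap U_r$. On the connected set $U_r\setminus B_f$, it is a covering of $B(f(x_0),r)\setminus f(B_f\cap U_r)$ with $i(x_0,f)$ sheets.

Choose $U=U_r$ and a ball $D$ with $U\subset D\subset U_{r_0}$. Let $a,b\in U\setminus S$ have the same image. Since $D\setminus B_f$ is simply connected, the restriction of $f$ to it lifts through the covering $f|_{U_{r_0}\setminus B_f}$ to a map sending $a$ to $b$. This lift maps $U\setminus S$ into itself, and so restricts to a deck transformation of that finite connected covering. This proves i.

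Extend each deck transformation by the identity on $S$. The extension is continuous, because $f|_U$ is proper and its fibers over $f(S)$ are single points. This gives ii.

The set $f(S)$ is homeomorphic to $S$, so it has dimension at most $n-3$. By \eqref{eq:alex}, $H_1(f(U)\setminus f(S);\Z)=0$, and therefore $\Gamma$ is perfect. Finally, suppose that $A\cong\Z_\ell\times\Z_\ell$ is a subgroup of $\Gamma$. By ii, every term of the sum in (T2) vanishes. Then $n=n(A)\le\dim S$, which is false.
\end{proof}

\subsection{Proof of Theorem \ref{thm:size}}
Suppose that $\HH^{n-2}(B_f)=0$, and apply Lemma \ref{lem:action}. The only nontrivial perfect group of order less than $120$ is the alternating group $A_5$, which contains $\Z_2\times\Z_2$. Hence every branch point has index at least $120$.

Being perfect, $\Gamma$ is not a $2$-group, so it has an element of odd prime order. By (T1), the components of $S$ are cohomology manifolds of even codimension. This codimension is at least $4$, since $\dim S\le n-3$. That is impossible for $n=3$. For $n=4$ it makes $S$, and hence $f(S)$, discrete. Then $f(U)\setminus f(S)$ is simply connected and $\Gamma$ is trivial, again a contradiction. This proves the first assertion.

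Now let $n\ge5$ and suppose that $\HH^{n-4}(B_f)=0$. Lemma \ref{lem:action} still applies. We have $\dim f(S)\le n-5$, so \eqref{eq:alex} gives
\begin{equation}\label{eq:H3}
H_3(f(U)\setminus f(S);\Z)=0 .
\end{equation}
Choose normal neighborhoods $W_0\subset W_1\subset W_2\subset W_3=U$ of $x_0$, with a ball between any two consecutive ones. They are $\Gamma$-invariant. Each inclusion $W_m\setminus S\to W_{m+1}\setminus S$ factors through the complement of $S$ in a ball, which is $3$-connected.

Let $E\Gamma$ be a contractible free $\Gamma$-complex and $B\Gamma=E\Gamma/\Gamma$. Extending over one orbit of cells at a time, we obtain equivariant maps from the $m$-skeleton of $E\Gamma$ into $W_m\setminus S$, for $m=0,1,2,3$. Passing to quotients and composing with the classifying map of the covering gives
\[
B\Gamma^{(3)}\longrightarrow f(U)\setminus f(S)\longrightarrow B\Gamma .
\]
This composition is homotopic to the inclusion of the $3$-skeleton, so it is onto on $H_3$. By \eqref{eq:H3}, $H_3(\Gamma;\Z)=0$.

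On the other hand, Lemma \ref{lem:action}.iii implies that each Sylow subgroup of $\Gamma$ is cyclic or generalized quaternion. They cannot all be cyclic, since $\Gamma$ would then be solvable. So (T3) gives $H_3(\Gamma;\Z)\ne0$. This contradiction completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:dil}}
In cases i and ii, Lemma \ref{lem:dil} gives $\HH^{n-2}(B_f)=0$. The local index never exceeds the maximal number of preimages of a point. So $B_f$ is empty by (Q1) and the first assertion of Theorem \ref{thm:size}. In case iii we may assume $n\ge5$, by case i. Then Lemma \ref{lem:dil} gives $\HH^{n-4}(B_f)=0$, and the second assertion of Theorem \ref{thm:size} applies. \qed

\section{Corrugations and the proof of Lemma \ref{lem:reset}}\label{s:reset}

In this section, a quantity is \emph{controlled} if it is bounded in terms of $M$ and $n$ only. Bounds for derivatives may also depend on their order. Put $R=10M$. Fix a smooth function $0\le\beta\le1$ on $\R^{n-k}$, equal to $1$ near $0$ and supported in $(-\frac12,\frac12)^{n-k}$.

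Call a smooth map $u:V_{1/2}\to\R^n$ \emph{regular} if $(Du)^{-1}$ and all derivatives of $u$ of positive order are controlled. Let $\gamma_u$ be the Riemannian metric on $\R^k$ induced by $t\mapsto u(t,0)$.

We describe two moves. Each replaces a regular map $u$ by $u\circ\chi$, where $\chi$ is a perturbation supported in $V_{1/2}$ with controlled bounds. The result is again regular. Only $2k+1$ moves will be made, so all bounds stay controlled.

\subsection{Straightening the normal derivatives}\label{ss:straight}
Let $\kappa\in\{1,R\}$. Apply the Gram-Schmidt process to the columns of $Du(t,0)$, and let $\nu_1(t),\dots,\nu_{n-k}(t)$ be the last $n-k$ vectors obtained. They form an orthonormal frame normal to $u|_{\R^k}$. Define the matrix $Q(t)$ by
\[
Du(t,0)\,Q(t)=\big[\partial_{t_1}u,\dots,\partial_{t_k}u,\ \kappa\nu_1,\dots,\kappa\nu_{n-k}\big].
\]
Then $Q$ is upper triangular with positive diagonal, and its first $k$ columns are those of the identity $I$. The matrix $Q$, its inverse and its derivatives are controlled. Hence $Q_\sigma=(1-\sigma)I+\sigma Q$ has controlled inverse for $0\le\sigma\le1$.

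Let $\chi$ be the time one map of the time-dependent vector field
\[
X_\sigma(t,y)=\beta(y)\,(Q(t)-I)\,Q_\sigma(t)^{-1}\,(0,y),\qquad 0\le\sigma\le1 .
\]
This field and its derivatives are controlled, and it vanishes on $\R^k$. Its derivative at $(t,0)$ is $(Q-I)Q_\sigma^{-1}$, because that matrix annihilates $\R^k$. The linearized flow at $(t,0)$ is therefore $Q_\sigma$, and $D\chi(t,0)=Q(t)$. We conclude that
\begin{equation}\label{eq:straight}
\gamma_{u\circ\chi}=\gamma_u,\qquad\partial_{y_l}(u\circ\chi)(t,0)=\kappa\nu_l(t),\quad1\le l\le n-k .
\end{equation}

\subsection{Corrugating in one direction}\label{ss:corr}
This move is a form of the basic step in \cite{Nash,Kuiper}, arranged so as to come from an ambient diffeomorphism. Fix $1\le i\le k$, and assume that $\partial_{y_1}u(t,0)=\nu_1(t)$ is a unit normal to $u|_{\R^k}$. We construct $\chi$ such that
\begin{equation}\label{eq:corr}
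\big|\gamma_{u\circ\chi}-\gamma_u-R^2\,dt_i^2\big|\le1/k ,
\end{equation}
where the norm is the operator norm of a quadratic form.

For $A>0$, parametrize the graph of $A\sin$ at constant speed, starting from the origin, as
\[
\theta\longmapsto\big(\theta+a(A,\theta),\ b(A,\theta)\big),
\]
with $a$ and $b$ of period $2\pi$ in $\theta$. The functions $a$ and $b$ are smooth in both variables, and
\begin{equation}\label{eq:speed}
1+a_\theta>0,\qquad(1+a_\theta)^2+b_\theta^2=\tau(A)^2,\qquad
\tau(A)=\frac1{2\pi}\int_0^{2\pi}\sqrt{1+A^2\cos^2z}\,dz .
\end{equation}
The speed $\tau$ is a diffeomorphism of $(0,\infty)$ onto $(1,\infty)$.

Let $\xi(t)\in\R^k$ be the vector that is $\gamma_u$-orthogonal to $\ker dt_i$ and satisfies $dt_i(\xi)=1$. Let $c(t)$ be its $\gamma_u$-length, and define $A(t)$ by
\[
c(t)^2\big(\tau(A(t))^2-1\big)=R^2 .
\]
The functions $\xi$, $c^{\pm1}$ and $A^{\pm1}$ are controlled, together with their derivatives. For a large frequency $\omega$, and with $e_1$ the first basis vector of $\R^{n-k}$, set
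\[
\chi(t,y)=(t,y)+\frac{\beta(y)}\omega\Big(a(A(t),\omega t_i)\,\xi(t),\ \ c(t)\,b(A(t),\omega t_i)\,e_1\Big).
\]
With a controlled constant in the error term,
\[
D\chi=I+\beta\,(a_\theta\xi,\ c\,b_\theta e_1)\otimes dt_i+O(\omega^{-1}).
\]
Thus $\det D\chi=1+\beta a_\theta+O(\omega^{-1})$. By \eqref{eq:speed}, this has a controlled positive lower bound once $\omega$ exceeds a controlled threshold. Then $\chi$ is a local diffeomorphism at bounded distance from the identity, and hence a diffeomorphism of $\R^n$. It is the identity outside $V_{1/2}$.

We have $Du(\chi(t,0))=Du(t,0)+O(\omega^{-1})$. Up to errors $O(\omega^{-1})$, the derivative of $u\circ\chi$ at $(t,0)$ therefore agrees with $Du(t,0)$ on $\ker dt_i\subset\R^k$, and sends $\xi$ to
\[
(1+a_\theta)\,Du(t,0)\xi+c\,b_\theta\,\nu_1 .
\]
This vector is orthogonal to $Du(t,0)(\ker dt_i)$. By \eqref{eq:speed}, its squared length is $c^2\tau(A)^2=c^2+R^2$. Hence
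\[
\gamma_{u\circ\chi}=\gamma_u+R^2dt_i^2+O(\omega^{-1}).
\]
We now fix $\omega$, depending only on $M$ and $n$, so large that \eqref{eq:corr} holds. With $\omega$ fixed, $\chi$ is a perturbation with controlled bounds.

\subsection{Proof of Lemma \ref{lem:reset}}
Let $\psi$ satisfy \eqref{eq:class}. Mollifying $\psi$ at a small scale that depends only on $M$ and $n$, we obtain a regular map $u$ with
\begin{equation}\label{eq:moll}
|Du|\le M,\qquad|D\psi\,(Du)^{-1}-I|\le\tfrac1{10}\qquad\text{on }V_{1/2}.
\end{equation}
For $i=1,\dots,k$ in turn, apply the move of \S\ref{ss:straight} with $\kappa=1$, and then the move of \S\ref{ss:corr} in the direction $t_i$. Finish with the move of \S\ref{ss:straight} with $\kappa=R$. The result is $u\circ\chi$, where $\chi$ is supported in $V_{1/2}$ and belongs to a bounded family $\mathcal X$ depending only on $M$ and $n$.

By \eqref{eq:straight}, \eqref{eq:corr} and $0\le\gamma_u\le M^2|dt|^2$,
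\[
(R^2-1)|dt|^2\le\gamma_{u\circ\chi}\le(R^2+M^2+1)|dt|^2 .
\]
Along $\R^k$, the $y$-derivatives of $u\circ\chi$ have length $R$, and are orthogonal to each other and to the $t$-derivatives. Since $R=10M$, the singular values of $R^{-1}D(u\circ\chi)$ on $\R^k$ lie in $[\frac9{10},\frac{11}{10}]$. Furthermore,
\[
D(\psi\circ\chi)=\big(D\psi\,(Du)^{-1}\big)(\chi)\;D(u\circ\chi).
\]
By \eqref{eq:moll}, the singular values of $R^{-1}D(\psi\circ\chi)$ on $\R^k$ thus lie in $[\frac45,\frac54]$.

Finally, \eqref{eq:class} and the bounds for $\chi$ give $|D^2(\psi\circ\chi)|\le M'$ on $V_1$, with $M'$ controlled. The singular values therefore remain in $[\frac12,2]$ on $V_{\ep_0}$, for some $\ep_0>0$ depending only on $M$ and $n$. This is \eqref{eq:reset}. \qed

\end{document}
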